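\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]
\newcommand\bR{\mathbb{R}}
\newcommand\bZ{\mathbb{Z}}
\newcommand\cA{\mathcal{A}}
\newcommand\cB{\mathcal{B}}
\newcommand\cC{\mathcal{C}}
\newcommand\cR{\mathcal{R}}
\newcommand\eps{\varepsilon}
\newcommand\ly{\langle y\rangle}

\begin{document}

\title[Almost second-order convergence]{Almost second-order convergence of difference approximations for uniformly nondegenerate elliptic Bellman's equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study monotone finite-difference approximations for uniformly elliptic Bellman's equations in bounded domains. For the scheme for which Krylov obtained the rate $h^{2/3}$ we prove the optimal rate $h$, assuming only Lipschitz coefficients. With centered first differences and linear interpolation at the boundary, the error is $O(h^{2}\ln(1/h))$ for $C^{1,1}$ coefficients and smooth domains and boundary data. For $C^{\theta}$ coefficients, $0<\theta<2$, we obtain the optimal rate $h^{\theta}$.
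\end{abstract}

\maketitle

Monotone, stable, and consistent approximations of fully nonlinear second-order equations converge by a theorem of Barles and Souganidis \cite{BS}, which gives no rate. For Bellman's equations, error bounds in terms of the mesh size $h$ originate with Krylov \cite{Kr97,Kr00}. Barles and Jakobsen \cite{BJ05,BJ07} treated general monotone schemes, obtaining the rate $h^{1/5}$ for finite differences. For schemes built from pure second differences, Dong and Krylov obtained the rate $h^{1/2}$ in domains \cite{DK07}. All these results allow degeneracy. The rate $h$ was proved in \cite{DK05} for weakly nondegenerate equations with constant coefficients in the whole space. For uniformly elliptic equations without convexity there are algebraic rates with a small unspecified exponent, see \cite{CS,Tu,Kr15}.

The work closest to ours is Krylov's article \cite{Kr14}. It gives the rate $h^{2/3}$ for uniformly nondegenerate Bellman's equations with $C^{1,1}$ coefficients in $C^{2}$ domains, and we know of no better published bound for this class. Here we show that the same scheme converges with the rate $h$, which cannot be improved, and that Lipschitz coefficients are enough. We also show that only the one-sided first differences and the treatment of the boundary limit the rate to $h$. After the standard corrections of these two features the error becomes $O(h^{2}\ln(1/h))$.

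Up to the logarithm, this is the rate that Taylor's formula gives for $C^{4}$ solutions. Solutions of Bellman's equations are far from being that smooth: Fern\'andez-Real \cite{FR} has constructed homogeneous solutions of any degree between $2$ and $3$ for equations with constant coefficients. In one space dimension more regularity is available, and Song \cite{So} recently used it to get an almost first-order bound in the related central limit theorem of Peng. Our exponents depend neither on the dimension nor on the ellipticity constants.

From \cite{Kr97,Kr14} we take the plan of mollifying each of the two solutions so as to get an approximate supersolution of the other equation. In those papers the resulting consistency error is estimated by its absolute value, which forces the mollification scale to be much larger than $h$. The new point here is to mollify at a scale comparable to $h$, with a kernel having a heavy tail. The main part of the consistency error is then absorbed into the kernel without destroying its positivity.

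\section{Main results}\label{sec main}

Let $l_{k}\in\bR^{d}$, $k=\pm1,\dots,\pm d_{1}$, be fixed vectors. For $h>0$ put
$$
\delta_{h,k}u(x)=\frac{u(x+hl_{k})-u(x)}{h},
$$
$$
\Delta_{h,k}u(x)=\frac{u(x+hl_{k})-2u(x)+u(x-hl_{k})}{h^{2}},
$$
and let $\delta_{0,k}=l_{k}\cdot D$, $\Delta_{0,k}=(l_{k}\cdot D)^{2}$. Given a nonempty set $A$ and real functions $a^{\alpha}_{k},b^{\alpha}_{k},c^{\alpha},f^{\alpha}$ on $\bR^{d}$, $\alpha\in A$, define for $s\geq0$
$$
L^{\alpha}_{s}u=a^{\alpha}_{k}\Delta_{s,k}u+b^{\alpha}_{k}\delta_{s,k}u-c^{\alpha}u,
\qquad F_{s}[u]=\sup_{\alpha\in A}(L^{\alpha}_{s}u+f^{\alpha}).
$$
Repeated indices are summed. Thus $F_{0}[v]=0$ is Bellman's equation, and $F_{h}[u]=0$ is its approximation from \cite{Kr14}.

For $\theta\in(0,1]$ let $\cC^{\theta}=C^{0,\theta}(\bR^{d})$, and for $\theta\in(1,2]$ let $\cC^{\theta}=C^{1,\theta-1}(\bR^{d})$. The norms include the sup norm. In particular, $\cC^{1}=C^{0,1}$ and $\cC^{2}=C^{1,1}$. Set
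$$
\omega_{\theta}(h)=h^{\theta}\quad\text{for}\quad\theta<2,\qquad\omega_{2}(h)=h^{2}\ln(1/h).
$$
We fix $\theta\in(0,2]$ and $\delta,K\in(0,\infty)$, and impose the following conditions throughout.

\begin{assumption}\label{as 1}
The vectors $l_{k}$ span $\bR^{d}$, have rational coordinates, and satisfy $|l_{k}|\leq1$, $l_{-k}=-l_{k}$.
\end{assumption}

\begin{assumption}\label{as 2}
We have $a^{\alpha}_{k}\geq\delta$ and $c^{\alpha}\geq0$, and the $\cC^{\theta}$-norms of $a^{\alpha}_{k},b^{\alpha}_{k},c^{\alpha},f^{\alpha}$ do not exceed $K$. If $\theta>1$, then also $b^{\alpha}_{-k}=-b^{\alpha}_{k}$.
\end{assumption}

\begin{assumption}\label{as 3}
We are given $g\in\cC^{2}$ and a bounded domain $\Omega$ which has an exterior ball of a fixed radius $R_{0}\in(0,1]$ at every boundary point.
\end{assumption}

\begin{remark}
By Theorem 3.1 of \cite{Kr11}, every uniformly elliptic Bellman's equation with $\cC^{\theta}$ coefficients and $c^{\alpha}\geq0$ can be written in this form. The condition $b^{\alpha}_{-k}=-b^{\alpha}_{k}$ says that the first differences are centered. It does not restrict the differential equation, which is unchanged if $b^{\alpha}_{k}$ is replaced with $(b^{\alpha}_{k}-b^{\alpha}_{-k})/2$. The hypotheses of \cite{Kr14} imply ours with $\theta=1$ and, after this replacement, with any $\theta\leq2$.
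\end{remark}

We use the following known facts about the problem
\begin{equation}\label{bvp}
F_{0}[v]=0\quad\text{in }\Omega,\qquad v=g\quad\text{on }\partial\Omega.
\end{equation}
Assertions (i) and (ii) are due to Safonov \cite{Sa}. Assertion (iii) follows from Theorem 1.2 of \cite{DKL} and Alexandrov's maximum principle.

\begin{theorem}\label{th known}
(i) Problem \eqref{bvp} has a unique solution $v\in C^{2}(\Omega)\cap C(\bar\Omega)$.

(ii) If $\partial\Omega$ and $g$ are of class $C^{2+\beta}$, $\beta>0$, then $v\in C^{2+\beta'}(\bar\Omega)$ for some $\beta'>0$.

(iii) If $\partial\Omega\in C^{1,1}$, then $v\in W^{2}_{p}(\Omega)$ for all $p<\infty$.
\end{theorem}

The integer combinations of the $l_{k}$ form a lattice $\Gamma$ of full rank. By $\Gamma_{h}$ we mean an arbitrary translate of $h\Gamma$, and $\Gamma_{0}=\bR^{d}$. Let
$$
\rho(x)={\rm dist}\,(x,\bR^{d}\setminus\Omega),\qquad\Omega_{r}=\{\rho>r\},\qquad Q_{h}=\Omega\cap\Gamma_{h},
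$$
and let $Q^{o}_{h}$ consist of those $x\in Q_{h}$ for which all the segments $[x,x+hl_{k}]$ lie in $\Omega$. In the next three theorems $h\in(0,h_{0}]$, and the constants $h_{0}>0$ and $N$ depend neither on $h$ nor on the choice of the translate.

\begin{theorem}\label{th first}
Let $\theta\in(0,1]$. There is a unique function $v_{h}$ on $\Gamma_{h}$ such that $F_{h}[v_{h}]=0$ in $\Gamma_{h}\cap\Omega_{h}$ and $v_{h}=g$ in $\Gamma_{h}\setminus\Omega_{h}$. It satisfies
$$
|v_{h}-v|\leq Nh^{\theta}\quad\text{in }Q_{h}.
$$
\end{theorem}

As the translate varies, these functions make up the function $v_{h}$ of \cite{Kr14}. Hence the bound $Nh^{2/3}$ proved there can be replaced with $Nh$.

To go beyond the first order we use interpolation at the boundary in the manner of Collatz \cite{Co}. For $x\in Q_{h}\setminus Q^{o}_{h}$ let $\sigma\in(0,1]$ be the least number such that $x^{+}:=x+\sigma hl_{k}\in\partial\Omega$ for some $k$, and fix such a $k$. Let $\tau$ be the least number in $(0,1]$ with $x-\tau hl_{k}\in\partial\Omega$, or $\tau=1$ if there is none, and put $x^{-}=x-\tau hl_{k}$. Then $\tau\geq\sigma$ and $x^{-}\in Q_{h}\cup\partial\Omega$. The boundary condition is
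\begin{equation}\label{collatz}
u(x)=\frac{\tau u(x^{+})+\sigma u(x^{-})}{\sigma+\tau}\quad\text{in }Q_{h}\setminus Q^{o}_{h},\qquad u=g\quad\text{on }\partial\Omega.
\end{equation}

\begin{theorem}\label{th second}
Let $\theta\in(1,2]$ and $\partial\Omega\in C^{1,1}$. If $\theta=2$, assume also that $\partial\Omega$ and $g$ are of class $C^{2+\beta}$ for some $\beta>0$. Then the equation $F_{h}[u]=0$ in $Q^{o}_{h}$ with condition \eqref{collatz} has a unique solution $\bar v_{h}$, and in $Q_{h}$
$$
|\bar v_{h}-v|\leq Nh^{\theta}\quad\text{if }\theta<2,\qquad
|\bar v_{h}-v|\leq Nh^{2}\ln(1/h)\quad\text{if }\theta=2.
$$
\end{theorem}

In particular, for the data allowed in \cite{Kr14} the corrected scheme converges with every order less than $2$. Both theorems follow from the next one, which does not refer to any particular boundary condition.

\begin{theorem}\label{th core}
Let $v\in\cC^{\theta}\cap C^{2}(\Omega)$ satisfy $F_{0}[v]=0$ in $\Omega$. Let $\Gamma_{h}\cap\Omega_{h}\subset O\subset Q^{o}_{h}$, and let $u$ be a function on $Q_{h}$ with $F_{h}[u]=0$ in $O$. Then
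$$
\max_{Q_{h}}|u-v|\leq N\omega_{\theta}(h)+\max_{Q_{h}\setminus O}|u-v|.
$$
Here $N$ and $h_{0}$ depend only on $\theta,\delta,K,\{l_{k}\},\Omega$, and the $\cC^{\theta}$-norm of $v$.
\end{theorem}

\begin{example}
None of the powers of $h$ in Theorems \ref{th first} and \ref{th second} can be increased. Take $\Omega=(0,1)$, $l_{\pm1}=\pm1$, $g=0$, $h=2^{-n}$, and $\Gamma_{h}=h\bZ$.

(a) Let $\theta=1$. For $v''-v+1=0$ we have $v_{h}(h)=0$, whereas $v(h)/h\to\tanh(1/2)$. Once the zero vector is added to the $l_{k}$, this example meets all the hypotheses of \cite{Kr14}.

(b) Let $\theta=2$. For $v''+2=0$, the error $e=\bar v_{h}-v$ satisfies $|e(h)-e(2h)/2|=h^{2}$.

(c) Let $\theta\ne1,2$. Consider $v''+f=0$ with the Weierstrass function $f=\sum_{j\geq0}2^{-j\theta}\cos\xi_{j}x\in\cC^{\theta}$, where $\xi_{j}=2^{j+1}\pi$. Then $v=\sum_{j}2^{-j\theta}\xi_{j}^{-2}(\cos\xi_{j}x-1)$. The function
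$$
u=\sum_{j<n}2^{-j\theta}\frac{h^{2}(\cos\xi_{j}x-1)}{4\sin^{2}(h\xi_{j}/2)}+\frac{x(1-x)}{2}\sum_{j\geq n}2^{-j\theta}
$$
solves $\Delta_{h,1}u+f=0$ on the grid and vanishes at $0$ and $1$. Since $\sin^{-2}t-t^{-2}$ is bounded on $(0,\pi/2]$, we get $(u-v)(1/2)\geq h^{\theta}/8-Nh^{2}$. The second differences of $u$ are bounded, so the maximum principle gives $u-v_{h}=O(h)$ and $u-\bar v_{h}=O(h^{2})$.

We do not know whether the logarithm is necessary for $\theta=2$.
\end{example}

Sections \ref{sec max} and \ref{sec int} contain a maximum principle and interior estimates. The mollifier is constructed in Section \ref{sec ker}, and its main property is proved in Section \ref{sec tr}. Theorem \ref{th core} is proved in Section \ref{sec core}, and Theorems \ref{th first} and \ref{th second} in Section \ref{sec end}.

Below $B_{r}(x)$ is an open ball, $B_{r}=B_{r}(0)$, and $\omega=\omega_{\theta}(h)$. The letter $N$ stands for constants depending only on the quantities listed in Theorem \ref{th core}. We always take $h$ small. In particular $h\leq\delta/K$, so that $L^{\alpha}_{h}u(x)$ is nondecreasing in the values of $u$ at points other than $x$. Functions to which $L^{\alpha}_{0}$ is applied in an open set are assumed to be of class $C^{2}$ there.

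\section{On the maximum principle}\label{sec max}

In this section $s\in\{0,h\}$. If $s=0$, then $O$ is an open subset of $\Omega$ and $z\in C^{2}(O)\cap C(\bar O)$. If $s=h$, then $O\subset Q^{o}_{h}$, the set $\partial O$ consists of the points $x+hl_{k}\notin O$ with $x\in O$, and $z$ is a function on $O\cup\partial O$.

\begin{lemma}\label{lem max}
There are constants $\mu,T_{0}\geq2$ with the following property. Let $R$ run through a nonempty finite subset of $[T_{0}h,R_{0}]$, let $C_{R}>0$, and suppose that
$$
\sup_{\alpha}L^{\alpha}_{s}z\geq-\sum_{R}C_{R}R^{\mu}(R+\rho)^{-\mu-2}\quad\text{in }O.
$$
Put $\Phi_{R}=1-(1+\rho/R)^{-\mu}$ and $\Phi=\sum_{R}C_{R}\Phi_{R}$. Then
$$
z\leq\Phi+\max_{\partial O}(z-\Phi)_{+}\quad\text{in }O.
$$
\end{lemma}

\begin{proof}
Let $B_{R}(y)$ be an exterior ball touching $\partial\Omega$, and let $\phi(x)=1-R^{\mu}|x-y|^{-\mu}$. In $\Omega$ we have $\phi\geq0$ and, for $R\geq2h$,
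$$
L^{\alpha}_{0}\phi\leq-\mu(\mu/N-N)R^{\mu}|x-y|^{-\mu-2},
$$
$$
|L^{\alpha}_{h}\phi-L^{\alpha}_{0}\phi|\leq N(\mu)hR^{\mu}|x-y|^{-\mu-3},
$$
where in the first line $N$ is independent of $\mu$. Choosing first $\mu$ and then $T_{0}$ large, we get
\begin{equation}\label{barrier}
L^{\alpha}_{s}\phi\leq-R^{\mu}|x-y|^{-\mu-2}\quad\text{in }\Omega.
\end{equation}

Let $\vartheta>1$, and suppose that the maximum of $z-\vartheta\Phi$ over $O\cup\partial O$ is positive and is attained at $x_{0}\in O$. For each $R$ let $B_{R}(y)$ be an exterior ball at a point of $\partial\Omega$ nearest to $x_{0}$, and call the corresponding function $\phi_{R}$. We have $|x-y|\geq R+\rho(x)$ in $\Omega$, with equality at $x_{0}$. Hence $\phi_{R}\geq\Phi_{R}$, with equality at $x_{0}$, and $z-\vartheta\sum C_{R}\phi_{R}$ also has a positive maximum at $x_{0}$. By \eqref{barrier}, for all $\alpha$,
$$
L^{\alpha}_{s}z(x_{0})\leq-\vartheta\sum_{R}C_{R}R^{\mu}(R+\rho(x_{0}))^{-\mu-2},
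$$
contrary to the hypothesis. It remains to let $\vartheta\downarrow1$.
\end{proof}

Note that $0\leq\Phi_{R}\leq\min(1,\mu\rho/R)$, and that $\Phi_{R}\geq1/2$ where $\rho\geq R$. The lemma will be used together with the inequality
\begin{equation}\label{supdiff}
\sup_{\alpha}L^{\alpha}_{s}(u-u')\geq F_{s}[u]-F_{s}[u'].
\end{equation}

\begin{corollary}\label{cor solv}
Let $O\subset Q^{o}_{h}$. The equation $F_{h}[u]=0$ in $O$ has a unique solution with prescribed values on $Q_{h}\setminus O$. Any two solutions $u,u'$ of this equation satisfy $\max_{Q_{h}}|u-u'|=\max_{Q_{h}\setminus O}|u-u'|$.
\end{corollary}

\begin{proof}
The last assertion, and with it uniqueness, follows from Lemma \ref{lem max} with $R=R_{0}$ and $C_{R}\downarrow0$. For existence take $\phi$ from \eqref{barrier} with $R=R_{0}$. For large $C$ the functions $\pm C(1+\phi)$ are a supersolution and a subsolution, and they enclose the prescribed values. For large $N$ the map which replaces $u$ in $O$ with $u+N^{-1}h^{2}F_{h}[u]$ is continuous and preserves order. Start from the function equal to $C(1+\phi)$ in $O$ and to the prescribed values elsewhere. The iterates decrease and are bounded below, so they converge to a solution.
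\end{proof}

\section{Interior estimates}\label{sec int}

Discrete $C^{2+\gamma}$ estimates for concave equations were obtained by Holtby \cite{Ho} and by Kuo and Trudinger \cite{KT02}. We derive the version we need by the compactness method of Caffarelli \cite{Ca} and Avellaneda and Lin \cite{AL}. It rests on two known facts.

\smallskip
(H) \emph{There is $\beta\in(0,1)$ such that the following holds for all small $s\geq0$. Let $|u|\leq1$ in $B_{2}\cap\Gamma_{s}$ and $|a_{k}\Delta_{s,k}u+b_{k}\delta_{s,k}u|\leq C$ in $B_{1}\cap\Gamma_{s}$, where $a_{k},b_{k}$ are functions with $\delta\leq a_{k}\leq K$, $|b_{k}|\leq K$. Then $|u(x)-u(y)|\leq N(1+C)(|x-y|+s)^{\beta}$ for $x,y\in B_{3/4}\cap\Gamma_{s}$.}
\smallskip

For $s=0$ this is the Krylov--Safonov estimate (see Chapter 4 of \cite{CC}). For nearest-neighbor operators on cubic lattices it is the H\"older estimate of Kuo and Trudinger \cite{KT90}. General $l_{k}$ reduce to that case. Indeed, the function $z\mapsto u(x+z_{1}l_{1}+\dots+z_{d_{1}}l_{d_{1}})$ satisfies a uniformly elliptic nearest-neighbor inequality on $s\bZ^{d_{1}}$ in a ball of fixed radius. Moreover, each $y\in s\Gamma$ equals $z_{1}l_{1}+\dots+z_{d_{1}}l_{d_{1}}$ for some $z\in s\bZ^{d_{1}}$ with $|z|\leq N|y|$.

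\smallskip
(EK) \emph{Let $H$ be a convex uniformly elliptic function of symmetric matrices, and let $u$ be a viscosity solution of $H(D^{2}u)=0$ in $B_{3/4}$. Then $\|u\|_{C^{2+\bar\gamma}(B_{1/4})}\leq N(\sup|u|+|H(0)|)$, where $\bar\gamma\in(0,1)$ and $N$ depend only on $d$ and the ellipticity constants.}
\smallskip

This is the Evans--Krylov theorem, see Theorem 6.6 of \cite{CC}. We fix $\gamma$ with $0<\gamma<\min(\bar\gamma,\theta)$.

\begin{lemma}\label{lem step}
There are constants $\tau\in(0,1/8]$, $\eps_{0}\in(0,1/2]$, and $N_{0}$ with the following property. Let $0\leq s\leq\eps_{0}$ and $0\in\Gamma_{s}$. In place of Assumption \ref{as 2} suppose that in $B_{1}$
$$
\delta\leq a^{\alpha}_{k}\leq K,\qquad|a^{\alpha}_{k}-a^{\alpha}_{k}(0)|,\ |b^{\alpha}_{k}|,\ |c^{\alpha}|,\ |f^{\alpha}-f^{\alpha}(0)|\leq\eps_{0}.
$$
If $|u|\leq1$ in $B_{2}\cap\Gamma_{s}$ and $F_{s}[u]=0$ in $B_{1}\cap\Gamma_{s}$, then there is a polynomial $p$ of degree at most two, with coefficients bounded by $N_{0}$, such that $|u-p|\leq\tau^{2+\gamma}$ in $B_{2\tau}\cap\Gamma_{s}$.
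\end{lemma}

\begin{proof}
The maximum of $u-16|x|^{2}$ and the minimum of $u+16|x|^{2}$ over $B_{1}\cap\Gamma_{s}$ are attained in $B_{1/2}$. The equation at these two points shows that $|\sup_{\alpha}f^{\alpha}(0)|\leq N$. Therefore, at each point of $B_{1}\cap\Gamma_{s}$, the quantity $a^{\alpha}_{k}\Delta_{s,k}u+b^{\alpha}_{k}\delta_{s,k}u$ is at least $-N$ for some $\alpha$ and at most $N$ for some $\alpha$. Taking convex combinations, we see that (H) applies with $C=N$.

Consider any sequence of equations and solutions as in the statement, with $\eps_{0}\to0$. By (H), along a subsequence the solutions converge to a continuous function $u_{\infty}$, uniformly on their grids in $B_{3/4}$. Along a further subsequence the functions
$$
X\mapsto\sup_{\alpha}[a^{\alpha}_{k}(0)\,l_{k}\cdot Xl_{k}+f^{\alpha}(0)]
$$
converge locally uniformly to a convex uniformly elliptic $H$ with $|H(0)|\leq N$. Let $\phi$ be smooth and let $u_{\infty}-\phi$ have a strict local maximum at $x_{0}$. Then the functions $u-\phi$ have local maxima on their grids at points tending to $x_{0}$, and the equations at those points give $H(D^{2}\phi(x_{0}))\geq0$. Minima are treated likewise. Thus $H(D^{2}u_{\infty})=0$ in the viscosity sense.

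By (EK), the second-order Taylor polynomial $p$ of $u_{\infty}$ at $0$ has coefficients bounded by $N_{0}$, and $|u_{\infty}-p|\leq N_{0}|x|^{2+\bar\gamma}$ in $B_{1/4}$. Here $N_{0}$ does not depend on the sequence. Fix $\tau\leq1/8$ with $2N_{0}(2\tau)^{2+\bar\gamma}\leq\tau^{2+\gamma}$. Then the conclusion holds for all sufficiently late terms of the subsequence. So there is no sequence of counterexamples with $\eps_{0}\to0$.
\end{proof}

\begin{lemma}\label{lem int}
There is $r_{0}\in(0,1]$ with the following property. Let $s\in\{0,h\}$, $x\in\Gamma_{s}$, $h\leq r\leq r_{0}$, and $F_{s}[u]=0$ in $B_{r}(x)\cap\Gamma_{s}$. Suppose that $|u-\ell|\leq Sr^{2}$ in $B_{2r}(x)\cap\Gamma_{s}$, where $\ell$ is affine and $S\geq1+|\ell(x)|+|D\ell|$. Then there is a polynomial $P$ of degree at most two such that
\begin{equation}\label{P1}
r^{-2}|(P-\ell)(x)|+r^{-1}|D(P-\ell)(x)|+|D^{2}P|\leq NS,
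\end{equation}
\begin{equation}\label{P2}
|(u-P)(x+y)|\leq NSr^{-\gamma}(|y|+s)^{2+\gamma}
\end{equation}
for $|y|<2r$, $x+y\in\Gamma_{s}$. In particular, $|\Delta_{s,k}u(x)|\leq NS$, and if $s=0$, then $|Du(x)-D\ell|\leq NSr$.
\end{lemma}

\begin{proof}
Let $x=0$, $r_{n}=\tau^{n}r$, $S_{n}=\tau^{n\gamma}S$, and $P_{0}=\ell$. We construct polynomials $P_{n}$ such that
\begin{equation}\label{ind}
|u-P_{n}|\leq S_{n}r_{n}^{2}\quad\text{in }B_{2r_{n}}\cap\Gamma_{s}.
\end{equation}
They will have the form $P_{n+1}(y)=P_{n}(y)+S_{n}r_{n}^{2}p_{n}(y/r_{n})$, where the coefficients of $p_{n}$ are bounded by $N_{0}$. By summing geometric series, all such $P_{n}$ satisfy \eqref{P1} with $N$ independent of $n$ and $r_{0}$.

Suppose that $P_{n}$ has been found and that $s\leq\eps_{0}r_{n}$. The function $S_{n}^{-1}r_{n}^{-2}(u-P_{n})(r_{n}y)$ solves in $B_{1}$ an equation with mesh size $s/r_{n}$, coefficients $a^{\alpha}_{k}(r_{n}y)$, $r_{n}b^{\alpha}_{k}(r_{n}y)$, $r_{n}^{2}c^{\alpha}(r_{n}y)$, and free terms
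$$
S_{n}^{-1}(L^{\alpha}_{s}P_{n}+f^{\alpha})(r_{n}y).
$$
The oscillation of each free term in $B_{1}$ is at most $N\tau^{-n\gamma}r_{n}^{\min(\theta,1)}\leq Nr_{0}^{\min(\theta,1)}$. So for small $r_{0}$ Lemma \ref{lem step} applies. It yields $p_{n}$, and \eqref{ind} holds for $n+1$.

If $s=0$, let $P=\lim P_{n}$. If $s=h$, stop at the first $n$ with $\eps_{0}r_{n}<s$ and let $P=P_{n}$. For every index $j$ that was reached we have $|P-P_{j}|\leq NS_{j}r_{j}^{2}$ in $B_{2r_{j}}$. Hence $|u-P|\leq NSr^{-\gamma}r_{j}^{2+\gamma}$ in $B_{2r_{j}}\cap\Gamma_{s}$. For $|y|+s>0$ the largest such $j$ with $|y|<2r_{j}$ satisfies $r_{j}\leq N(|y|+s)$, and \eqref{P2} follows. The case $|y|+s=0$ follows by continuity.
\end{proof}

\section{A mollifier with a heavy tail}\label{sec ker}

\begin{remark}
The following observation motivates the construction. Let $\cA_{s}=a_{k}\Delta_{s,k}$ have constant coefficients. Given a kernel $\zeta$, solve $\cA_{0}\kappa=\cA_{h}\zeta$. Then $\cA_{h}(\zeta*v)=\kappa*\cA_{0}v$. If $\kappa\geq0$, the inequality $\cA_{0}v+f\leq0$ gives $\cA_{h}(\zeta*v)+\kappa*f\leq0$, with no consistency error at all. It does no harm that $\kappa$ depends on $a_{k}$, since $\zeta$ does not.

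In general $\kappa-\zeta$ changes sign and decays like $h^{2}|y|^{-d-2}$. So we need $\zeta$ to have a tail of this order with a larger constant. The second moment of such a tail is the source of the logarithm. The second term in \eqref{lambda} below serves to absorb a further correction, due to the drift and the variable coefficients.
\end{remark}

Let $\eps=Mh\leq1/8$, where $M\geq2d$ will be fixed in Lemma \ref{lem kappa}. Until then all constants are independent of $M$. Put
$$
\nu=\ln(1/\eps),\qquad\ly=|y|+\eps,\qquad\cR=\{\eps,2\eps,4\eps,\dots\}\cap(0,1],
$$
\begin{equation}\label{lambda}
\lambda(r)=\eps^{2}r^{-2}+\eps^{2}\nu r^{-3/2},\qquad W(y)=\lambda(\ly)\ly^{-d}.
\end{equation}
The function $r^{2}\lambda(r)$ increases, $r^{3/2}\lambda(r)$ decreases, and $1\leq\lambda(\eps)\leq2$. The set $\cR$ has at most $N\nu$ elements. By these facts and direct summation,
\begin{equation}\label{sums}
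\lambda(r)\leq2\eps/r\quad(r\geq\eps),\qquad\sum_{r\in\cR}\lambda(r)r^{p}\leq N\omega_{p}(\eps)\quad(p=1,2,\theta).
\end{equation}

Let $m_{0}$ be Lebesgue measure, and let $m_{h}$ be the counting measure on $\Gamma_{h}$ multiplied by the volume of a fundamental cell. We write $m$ for either of them. Since $m(B_{r})\leq Nr^{d}$ for $r\geq h$, splitting into dyadic annuli gives
\begin{equation}\label{Wint}
\int_{|y|\geq r}W\,dm\leq N\lambda(r)\quad(r\geq\eps),\qquad\int_{B_{1}}W\ly^{\theta}\,dm\leq N\omega_{\theta}(\eps).
\end{equation}

We write $\hat\phi(\xi)=\int e^{-iy\cdot\xi}\phi(y)\,dy$. If $\xi\ne0$ and $hl_{k}\cdot\xi\in2\pi\bZ$ for all $k$, then $|\xi|\geq2\pi/h$. Hence Poisson's summation formula shows that
\begin{equation}\label{poisson}
\int\phi\,dm=\hat\phi(0)
\end{equation}
whenever $\phi$ is continuous, $\phi=O(|y|^{-d-1})$ at infinity, and $\hat\phi=0$ outside $B_{1/h}$.

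Take a nonzero, nonnegative, even function in $C^{\infty}_{0}(B_{1/2})$, and let $\eta$ be the square of its Fourier transform, normalized to have integral one. Then $\eta$ is an even nonnegative Schwartz function, $\eta>0$ in $\bar B_{1}$, and $\hat\eta\in C^{\infty}_{0}(B_{1})$. Define
$$
\zeta(y)=\frac1Z\sum_{r\in\cR}\lambda(r)r^{-d}\eta(y/r),\qquad Z=\sum_{r\in\cR}\lambda(r)\in[1,4].
$$
For Borel functions $u$ on $\Gamma_{s}$ of polynomial growth, $s\in\{0,h\}$, set
$$
J_{s}u(x)=\int\zeta(y-x)u(y)\,m_{s}(dy),\qquad x\in\bR^{d}.
$$
This is a smooth function on $\bR^{d}$, also when $s=h$.

\begin{lemma}\label{lem zeta}
(i) We have $\zeta\geq W/N$ in $B_{1/2}$, and for $j=0,1,2$
$$
|D^{j}\zeta(y)|\leq NW(y)\ly^{-j}(1+|y|)^{-3}\quad\text{in }\bR^{d}.
$$

(ii) For $p=1,2,\theta$ we have $\int|y|^{p}\zeta\,dm\leq N\omega_{p}(\eps)$.

(iii) If $P$ is a polynomial of degree at most three, then
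$$
J_{s}P=P+\tfrac12\sigma_{ij}D_{ij}P,\qquad\sigma_{ij}=\int y_{i}y_{j}\zeta\,dy.
$$
\end{lemma}

\begin{proof}
For the lower bound keep only the term with the least $r\in\cR$ such that $r\geq|y|$. This $r$ is at most $2\ly$. For the upper bound note that
$$
|D^{j}[r^{-d}\eta(y/r)]|\leq Nr^{-d-j}\min(1,r/\ly)^{d+j+6}.
$$
Terms with $r\geq\ly$ occur only if $|y|\leq1$, and their sum is at most $NW\ly^{-j}$. A term with $r<\ly$ is at most $NW\ly^{-j}(r/\ly)^{4}$, because $r^{2}\lambda(r)$ increases. Summing over $r\leq\min(1,\ly)$ gives (i).

Assertion (ii) follows from \eqref{sums}, since $\int|y|^{p}r^{-d}\eta(y/r)\,dm\leq Nr^{p}$ for $r\geq h$. In (iii), by \eqref{poisson}, we may take $s=0$, and then we use that $\zeta$ is even and has integral one.
\end{proof}

We write $\sigma\prec C|\xi|^{p}$ if $|D^{n}\sigma(\xi)|\leq N(n)C|\xi|^{p-n}$ for all $n\geq0$ and $0<|\xi|\leq1/h$. By Leibniz's formula such relations can be multiplied.

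\begin{lemma}\label{lem symb}
(i) We have $\hat\zeta\prec1$ and $D\hat\zeta\prec\eps^{2}\nu|\xi|$.

(ii) Let $p\in\{1,2\}$, $\sigma\prec C|\xi|^{p}$, and $\sigma=0$ outside $B_{1/\eps}$. Then $\sigma=\hat\phi$, where $\int\phi\,dm=0$ and
$$
|D^{j}\phi(y)|\leq NC\ly^{-d-p-j},\qquad j=0,1,2.
$$
\end{lemma}

\begin{proof}
(i) We have $D\hat\eta(0)=0$, and $r|\xi|\leq1$ on the support of $\hat\eta(r\xi)$. Hence $\hat\eta(r\xi)\prec1$ and $D[\hat\eta(r\xi)]\prec r^{2}|\xi|$. Now use \eqref{sums} with $p=2$.

(ii) By a dyadic partition of unity write $\sigma=\sum\hat\phi_{r}$, where $r=\eps,2\eps,4\eps,\dots$ and $\hat\phi_{r}$ is supported in $\{1/2\leq r|\xi|\leq2\}$. Integration by parts gives
$$
|D^{j}\phi_{r}(y)|\leq NCr^{-d-p-j}(1+|y|/r)^{-d-5},
$$
and we sum over $r$. The integral of $\phi$ vanishes by \eqref{poisson}.
\end{proof}

In the next lemma $(s,t)$ is either $(0,h)$ or $(h,0)$. We are given numbers $a_{k}\in[\delta,K]$, $b_{k}\in[-K,K]$, and vectors $p_{k}$ with $|p_{k}|\leq K$. If $\theta>1$, we assume that $b_{-k}=-b_{k}$. Put $\cA_{s}=a_{k}\Delta_{s,k}$. If $\theta\leq1$, let $\cB=\cB^{*}=0$. If $\theta>1$, let
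$$
\cB\phi=(p_{k}\cdot y)\Delta_{s,k}\phi+b_{k}\delta_{s,k}\phi,\qquad
\cB^{*}\phi=\Delta_{s,k}[(p_{k}\cdot y)\phi]+b_{k}\delta_{s,-k}\phi.
$$
With respect to $m_{s}$, the operator $\cA_{s}$ is symmetric and $\cB^{*}$ is the formal adjoint of $\cB$.

\begin{lemma}\label{lem kappa}
One can fix $M\geq2d$ and $r_{1}\in(0,1/8]$, independently of $h,a_{k},b_{k},p_{k}$, so that for $\eps\leq r_{1}$ there is a smooth real function $\kappa$ with the following properties:

(i) $\kappa\geq0$ in $B_{r_{1}}$, and $|\kappa|\leq NW$ in $B_{1}$;

(ii) $\int\kappa\,dm=1$, and $\int_{|y|\geq r}|\kappa|\,dm\leq N\lambda(r)$ for $\eps\leq r\leq1$;

(iii) $|(\cA_{s}+\cB^{*})\kappa-\cA_{t}\zeta-b_{k}\delta_{t,-k}\zeta|\leq N\omega\ly^{-d-2}$ in $\bR^{d}$.
\end{lemma}

\begin{proof}
The symbol of $-\Delta_{s,k}$ is $q_{s,k}$, where
$$
q_{0,k}=(l_{k}\cdot\xi)^{2},\qquad q_{h,k}=2h^{-2}(1-\cos(hl_{k}\cdot\xi)).
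$$
We have $q_{s,k}\prec|\xi|^{2}$ and $q_{h,k}-q_{0,k}\prec h^{2}|\xi|^{4}$. Also $q_{s}:=a_{k}q_{s,k}\geq|\xi|^{2}/N$ for $|\xi|\leq1/h$, so that $1/q_{s}\prec|\xi|^{-2}$. Define $\phi_{0}$ and $\zeta_{0}$ by
$$
\hat\phi_{0}=\frac{q_{t}-q_{s}}{q_{s}}\,\hat\zeta\prec h^{2}|\xi|^{2},\qquad\zeta_{0}=\zeta+\phi_{0}.
$$
Then $\cA_{s}\zeta_{0}=\cA_{t}\zeta$, and by Lemma \ref{lem symb}
\begin{equation}\label{phi0}
|\phi_{0}|\leq Nh^{2}\ly^{-d-2}\leq NM^{-2}W.
\end{equation}

If $\theta\leq1$, put $\phi_{1}=0$. If $\theta>1$, we solve
\begin{equation}\label{eqphi1}
\cA_{s}\phi_{1}=b_{k}\delta_{t,-k}\zeta-\cB^{*}\zeta_{0}.
\end{equation}
Since $b_{-k}=-b_{k}$, the symbol of $b_{k}\delta_{s,-k}$ is $-i\beta_{s}$, where $\beta_{0}=b_{k}l_{k}\cdot\xi$ and $\beta_{h}=h^{-1}b_{k}\sin(hl_{k}\cdot\xi)$. Here $\beta_{s}\prec|\xi|$ and $\beta_{h}-\beta_{0}\prec h^{2}|\xi|^{3}$. Thus \eqref{eqphi1} holds if
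$$
\hat\phi_{1}=-\frac{i}{q_{s}}\big[(\beta_{s}-\beta_{t})\hat\zeta+\beta_{s}\hat\phi_{0}+q_{s,k}\,p_{k}\cdot D\hat\zeta_{0}\big].
$$
By Lemma \ref{lem symb}(i) we have $\hat\phi_{1}\prec\eps^{2}\nu|\xi|$. Therefore
\begin{equation}\label{phi1}
|D^{j}\phi_{1}|\leq N\eps^{2}\nu\ly^{-d-1-j}\quad(j\leq2),\qquad|\phi_{1}|\leq N\ly^{1/2}W.
\end{equation}

Let $\kappa=\zeta+\phi_{0}+\phi_{1}$. It is real, because $\hat\phi_{0}$ is real and even and $\hat\phi_{1}$ is imaginary and odd. In $B_{r_{1}}$ we have $\ly\leq2r_{1}$, and so
$$
\kappa\geq(N^{-1}-NM^{-2}-Nr_{1}^{1/2})W.
$$
We fix $M$ and $r_{1}$ so that the bracket is positive. From now on the constants may depend on $M$, and $\omega_{p}(\eps)\leq N\omega$ for $\theta\leq p\leq2$.

The rest of (i) and assertion (ii) follow from Lemmas \ref{lem zeta} and \ref{lem symb}, from \eqref{Wint}, \eqref{phi0}, \eqref{phi1}, and from the inequality $\eps^{2}\nu/r\leq\lambda(r)$, valid for $r\leq1$.

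To prove (iii), we bound differences by derivatives and note that $\ly$ changes by a bounded factor over distances at most $h$. If $\theta\leq1$, the left-hand side of (iii) equals
$$
|b_{k}\delta_{t,-k}\zeta|\leq NW\ly^{-1}\leq N\eps\ly^{-d-2}.
$$
If $\theta>1$, by \eqref{eqphi1} and \eqref{phi1} it equals $|\cB^{*}\phi_{1}|\leq N\eps^{2}\nu\ly^{-d-2}$.
\end{proof}

\section{On mollified supersolutions}\label{sec tr}

The next theorem turns a supersolution of either equation into an approximate supersolution of the other.

\begin{theorem}\label{th tr}
Let $(s,t)$ be $(0,h)$ or $(h,0)$, and let $x\in\bR^{d}$, $\eps\leq r\leq r_{1}$, $S\geq1$. Let $u$ be a bounded Borel function on $\Gamma_{s}$, of class $C^{2}$ in $B_{4r}(x)$ if $s=0$, such that
$$
F_{s}[u]\leq0\quad\text{in }B_{r}(x)\cap\Gamma_{s}.
$$
Let $P$ be a polynomial of degree at most two with $|P(x)|+|DP(x)|+|D^{2}P|\leq S$. Suppose that for all $y$ with $x+y\in\Gamma_{s}$
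\begin{equation}\label{h1}
|(u-P)(x+y)|\leq S\ly^{2}\min(1,\ly/r)^{\gamma},
\end{equation}
and that, if in addition $|y|<4r$, then for all $k$
\begin{equation}\label{h2}
|\delta_{s,k}(u-P)(x+y)|\leq S\ly,\qquad|\Delta_{s,k}u(x+y)|\leq S.
\end{equation}
Then
$$
F_{t}[J_{s}u](x)\leq NS(\omega+\lambda(r)).
$$
\end{theorem}

\begin{proof}
Since $\Gamma_{h}$ is an arbitrary translate, we may take $x=0$. We fix $\alpha$ and omit it. We write $(\phi,\psi)=\int\phi\psi\,dm_{s}$. Let $\kappa$ be the function from Lemma \ref{lem kappa} corresponding to $a_{k}(0)$, $b_{k}(0)$, and, if $\theta>1$, to $p_{k}=Da_{k}(0)$.

\emph{Step 1. Decomposition of $u$.} If $\theta\leq1$, let $\tilde P=P$. If $\theta>1$, let $\tilde P=P+\sum_{i}\tau_{i}y_{i}^{3}$, where the $\tau_{i}$ are determined by
$$
\cA_{0}(\tilde P-P)=-y\cdot D(L_{0}P+f)(0).
$$
This is possible with $|\tau_{i}|\leq NS$, because $\cA_{0}y_{i}^{3}$ is $y_{i}$ times a constant not less than $1/N$. In both cases $G:=L_{0}\tilde P+f$ satisfies
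$$
|G(0)|\leq NS,\qquad|G(y)-G(0)|\leq NS|y|^{\theta}\quad\text{in }B_{1},
$$
since for $\theta>1$ we have arranged that $DG(0)=0$. Second differences are exact on cubic polynomials. The first differences produce an error $O(Sh)$, and $O(Sh^{2})$ if they are centered. So $|L_{h}\tilde P-L_{0}\tilde P|\leq NS\omega$ in $B_{1}$, and
\begin{equation}\label{G}
|L_{\sigma}\tilde P(y)+f(y)-G(0)|\leq NS(|y|^{\theta}+\omega),\qquad y\in B_{1},\quad\sigma\in\{0,h\}.
\end{equation}

Take $\chi\in C^{\infty}_{0}(B_{3r})$ with $\chi=1$ in $B_{2r}$ and $|D^{j}\chi|\leq Nr^{-j}$ for $j\leq2$. Write
$$
u=\tilde P+U+V,\qquad U=\chi(u-\tilde P),\qquad V=(1-\chi)(u-\tilde P).
$$

\emph{Step 2. The terms $\tilde P$ and $V$.} By Lemma \ref{lem zeta}(ii),(iii) and \eqref{G},
\begin{equation}\label{poly}
L_{t}J_{s}\tilde P(0)+f(0)\leq G(0)+NS\omega.
\end{equation}
Next, $V=0$ in $B_{2r}$, and $|V|\leq NS\ly^{2}(1+|y|)$ by \eqref{h1}. By Lemma \ref{lem zeta}(i), $\zeta$ and its derivatives and differences of order at most two are bounded by $NW\ly^{-2}(1+|y|)^{-1}$. Hence \eqref{Wint} gives
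\begin{equation}\label{far}
|L_{t}J_{s}V(0)|\leq NS\lambda(r).
\end{equation}

\emph{Step 3. The term $U$.} We use \eqref{h1}, \eqref{h2}, and the product rules (with no summation in $k$)
$$
\delta_{s,k}(\chi\phi)=\chi(\cdot+sl_{k})\delta_{s,k}\phi+\phi\,\delta_{s,k}\chi,
$$
$$
\Delta_{s,k}(\chi\phi)=\chi\Delta_{s,k}\phi+\phi\Delta_{s,k}\chi+\delta_{s,k}\chi\,\delta_{s,k}\phi+\delta_{s,-k}\chi\,\delta_{s,-k}\phi.
$$
They show that on $\Gamma_{s}$
\begin{equation}\label{U}
|U|\leq NSr^{-\gamma}\ly^{2+\gamma},\qquad|\delta_{s,k}U|\leq NS\ly,\qquad|\Delta_{s,k}U|\leq NS.
\end{equation}
All three functions vanish outside $B_{4r}$. In particular, $|U|\leq NS\ly^{2}$. By Assumption \ref{as 2} it follows that
\begin{equation}\label{LU}
|L_{s}U|\leq NS,\qquad|L_{s}U-(\cA_{s}+\cB)U|\leq NS\ly^{\theta}.
\end{equation}

By the definition of $J_{s}$,
$$
L_{t}J_{s}U(0)=(\cA_{t}\zeta+b_{k}(0)\delta_{t,-k}\zeta,U)-c(0)(\zeta,U).
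$$
The last term is bounded by $NS\omega$, by Lemma \ref{lem zeta}(ii). By \eqref{U},
$$
\int\ly^{-d-2}|U|\,dm_{s}\leq NSr^{-\gamma}\int_{B_{3r}}\ly^{\gamma-d}\,dm_{s}\leq NS.
$$
Therefore Lemma \ref{lem kappa}(iii) and integration or summation by parts give
\begin{equation}\label{near1}
L_{t}J_{s}U(0)\leq(\kappa,(\cA_{s}+\cB)U)+NS\omega\leq(\kappa,L_{s}U)+NS\omega.
\end{equation}
In the second inequality we used \eqref{LU}, Lemma \ref{lem kappa}(i), and \eqref{Wint}.

Now the sign of $\kappa$ comes in. In $B_{r}\cap\Gamma_{s}$ we have $\kappa\geq0$ and, by \eqref{G},
$$
L_{s}U=L_{s}u-L_{s}\tilde P\leq-f-L_{s}\tilde P\leq-G(0)+NS(|y|^{\theta}+\omega).
$$
Outside $B_{r}$ we use $|L_{s}U|\leq NS$. By Lemma \ref{lem kappa}(i),(ii) and \eqref{Wint},
\begin{equation}\label{near2}
\begin{split}
(\kappa,L_{s}U)&\leq-G(0)\int_{B_{r}}\kappa\,dm_{s}+NS(\omega+\lambda(r))\\
&\leq-G(0)+NS(\omega+\lambda(r)).
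\end{split}
\end{equation}

When we combine \eqref{poly}, \eqref{far}, \eqref{near1}, and \eqref{near2}, the terms $G(0)$ cancel, and we get
$$
L_{t}J_{s}u(0)+f(0)\leq NS(\omega+\lambda(r)).
$$
Neither $J_{s}u$ nor $N$ depends on $\alpha$, so we can take the supremum.
\end{proof}

\section{Proof of Theorem \ref{th core}}\label{sec core}

By Corollary \ref{cor solv} it suffices to treat the solution $u$ which equals $v$ in $Q_{h}\setminus O$. We extend it by $v$ to all of $\Gamma_{h}$ and put
$$
e=u-v,\qquad E=\max_{\Gamma_{h}}|e|,\qquad u_{0}=v,\qquad u_{h}=u.
$$
We have to show that $E\leq N\omega$.

Fix $\vartheta\in(0,1/20]$ with $\vartheta\,{\rm diam}\,\Omega\leq\min(r_{0},r_{1},R_{0})$. Let $T$ be a parameter such that $\vartheta T\geq2\max(M,T_{0})$. In this section the constants $N$ are independent of $T$, and $h$ is so small that $T^{2}h\leq R_{0}$ and $\nu\omega\leq1/T$. Set
$$
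\Xi=E/T+T^{3}\omega.
$$
We will prove that $E\leq N\Xi$.

\emph{Step 1. The boundary layer.} Since $v\in\cC^{\theta}$, we have $|F_{h}[v]|\leq Nh^{\theta-2}$. By \eqref{supdiff}, $\sup_{\alpha}L^{\alpha}_{h}(\pm e)\geq-Nh^{\theta-2}$ in $O$. Apply Lemma \ref{lem max} to $\pm e$ in $O\cap\{\rho<R\}$, with the single value $R=T^{2}h$ and with $C_{R}=2E+NR^{2}h^{\theta-2}$. At each boundary point of this set either $e=0$ or $\rho\geq R$, so $|e|\leq C_{R}\Phi_{R}$ there. Hence $|e|\leq\mu C_{R}\rho/R$ in this set. It follows that
\begin{equation}\label{layer}
|e|\leq N\Xi\quad\text{in }\Gamma_{h}\setminus\Omega_{2Th}.
\end{equation}

\emph{Step 2. Approximate supersolutions.} For $x\in\Omega_{Th}$ put
$$
r=\vartheta\rho(x)\geq2\eps,\qquad S=r^{-2}(r^{\theta}+E)\geq1.
$$
We claim that for $(s,t)=(0,h)$ and for $(s,t)=(h,0)$
\begin{equation}\label{super}
F_{t}[J_{s}u_{s}](x)\leq Nr^{-2}(r^{\theta}+E)(\omega+\lambda(r)).
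\end{equation}
For this we check the hypotheses of Theorem \ref{th tr}, with $NS$ in place of $S$.

Let $x'\in\Gamma_{s}\cap B_{10r}(x)$. Let $\ell$ be the Taylor polynomial of $v$ at $x'$, of degree zero if $\theta\leq1$ and of degree one otherwise. Then for all $y$ with $x'+y\in\Gamma_{s}$
\begin{equation}\label{affine}
|(u_{s}-\ell)(x'+y)|\leq E+N|y|^{\theta}.
\end{equation}
Also $B_{r}(x')\subset\Omega_{h}$. So Lemma \ref{lem int} applies at $x'$, and
\begin{equation}\label{second}
|\Delta_{s,k}u_{s}|\leq NS\quad\text{in }\Gamma_{s}\cap B_{10r}(x).
\end{equation}

Now let $x'$ be a point of $\Gamma_{s}$ nearest to $x$, so that $|x-x'|\leq dh/2$, and let $P$ be the polynomial given by Lemma \ref{lem int} at $x'$. The required bound on $P$ follows from \eqref{P1}. For $|y|<r$, estimate \eqref{h1} follows from \eqref{P2}. For $|y|\geq r$ it follows from \eqref{P1} and \eqref{affine}, since then $E+|y|^{\theta}\leq S|y|^{2}$.

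It remains to bound the first differences of $\phi=u_{s}-P$. Let $|y|<4r$, $z=x+y\in\Gamma_{s}$, and let $\tau$ be the multiple of $h$ in $[\ly,\ly+h)$. The segment $[z,z+\tau l_{k}]$ lies in $B_{10r}(x)$. By \eqref{second} and \eqref{h1},
$$
|\delta_{s,k}\phi(z)|\leq\tau^{-1}|\phi(z+\tau l_{k})-\phi(z)|+NS\tau\leq NS\ly.
$$
This gives \eqref{h2}, and \eqref{super} follows.

\emph{Step 3. Errors of mollification.} By Lemma \ref{lem zeta}(iii), $J_{0}$ and $J_{h}$ reproduce affine functions. Since $v\in\cC^{\theta}$, Lemma \ref{lem zeta}(ii) yields
\begin{equation}\label{m1}
|J_{0}v-v|+|J_{h}v-v|\leq N\omega\quad\text{in }\bR^{d}.
\end{equation}
By Chebyshev's inequality, the measure $\zeta(y-x)\,m_{h}(dy)$ has mass at most $N\eps/(Th)\leq N/T$ outside $B_{Th}(x)$. If $\rho(x)\leq Th$, then \eqref{layer} applies inside this ball, so $|J_{h}e(x)|\leq N\Xi$. Thus
\begin{equation}\label{m2}
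|J_{h}u-v|\leq N\Xi\quad\text{outside }\Omega_{Th}.
\end{equation}

Finally, let $x\in\Gamma_{h}\cap\Omega_{Th}$, with $r$ and $S$ as in Step 2. For all $y\in h\Gamma$ we have
$$
|u(x+y)+u(x-y)-2u(x)|\leq N(|y|^{\theta}+E|y|/r).
$$
Indeed, if $0<|y|<r$, then $h\leq N|y|$, and by \eqref{P1} and \eqref{P2} the left-hand side is at most $NS|y|^{2}$. If $|y|\geq r$, it is at most $N|y|^{\theta}+4E$. We integrate this inequality against the even kernel $\zeta$ and use $\eps/r\leq N/T$. This gives
\begin{equation}\label{m3}
|J_{h}u-u|\leq N\Xi\quad\text{in }\Gamma_{h}\cap\Omega_{Th}.
\end{equation}

\emph{Step 4. Comparison.} Let $R$ run through $\cR\cap[\vartheta Th/2,R_{0}]$, and let
$$
C_{R}=N_{1}(R^{\theta}+E)(\omega+\lambda(R)).
$$
For each $x\in\Omega_{Th}$ one of these $R$ satisfies $R\leq\vartheta\rho(x)<2R$. For this $R$ we have $R^{\mu}(R+\rho(x))^{-\mu-2}\geq R^{-2}/N$. Since $F_{t}[u_{t}]=0$ in $\Gamma_{t}\cap\Omega_{Th}$, relations \eqref{supdiff} and \eqref{super} show that $z=u_{t}-J_{s}u_{s}$ satisfies the hypothesis of Lemma \ref{lem max} in this set, provided the constant $N_{1}$ is large enough.

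On the boundary of this set $\rho\leq Th$, so there $z\leq N\Xi$ by \eqref{layer}, \eqref{m1}, and \eqref{m2}. Furthermore, by \eqref{sums},
$$
\sum_{R}C_{R}\leq N\omega+NE\Big(\nu\omega+\frac{\eps}{\vartheta Th}\Big)\leq N\Xi.
$$
Lemma \ref{lem max} now gives $u_{t}\leq J_{s}u_{s}+N\Xi$ in $\Gamma_{t}\cap\Omega_{Th}$. In view of \eqref{m1} and \eqref{m3}, in $\Gamma_{h}\cap\Omega_{Th}$ we obtain
$$
u\leq J_{0}v+N\Xi\leq v+N\Xi,\qquad v\leq J_{h}u+N\Xi\leq u+N\Xi.
$$
Together with \eqref{layer} this shows that $E\leq N_{2}(E/T+T^{3}\omega)$, with $N_{2}$ independent of $T$. We fix an admissible $T\geq2N_{2}$, which also determines $h_{0}$. Since $E$ is finite, we conclude that $E\leq2N_{2}T^{3}\omega$.\qed

\section{Proof of Theorems \ref{th first} and \ref{th second}}\label{sec end}

\begin{proof}[Proof of Theorem \ref{th first}]
Existence and uniqueness follow from Corollary \ref{cor solv}. Extend $v$ by $g$ outside $\Omega$. We check that the extension is Lipschitz continuous.

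Let $g_{n}\to g$ be standard mollifications of $g$. The functions $F_{0}[g_{n}]$ are uniformly bounded. Apply Lemma \ref{lem max} with $R=R_{0}$ to $\pm(v-g_{n})$ and let $n\to\infty$. We get $|v-g|\leq N\rho$, where $N$ now also depends on $g$.

For $x\in\Omega$ and $r=\vartheta\rho(x)$, with $\vartheta$ from Section \ref{sec core}, it follows that $|v-v(x)|\leq Nr$ in $B_{2r}(x)$. Lemma \ref{lem int} with $s=0$ (in which case $h$ plays no role), $\ell\equiv v(x)$, and $S=N/r$ gives $|Dv(x)|\leq N$. Hence $v\in\cC^{1}\subset\cC^{\theta}$.

Now apply Theorem \ref{th core} with $O=\Gamma_{h}\cap\Omega_{h}$. In $Q_{h}\setminus O$ we have $|v_{h}-v|=|g-v|\leq Nh$, and the estimate follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th second}]
Given values on $Q_{h}\setminus Q^{o}_{h}$, solve $F_{h}[u]=0$ in $Q^{o}_{h}$, put $u=g$ on $\partial\Omega$, and compute new values from the right-hand side of the first equation in \eqref{collatz}. Since $x^{+}\in\partial\Omega$ and $\sigma/(\sigma+\tau)\leq1/2$, Corollary \ref{cor solv} shows that this map is a contraction in the maximum norm. So $\bar v_{h}$ exists and is unique.

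The function $v$ extends from $\bar\Omega$ to an element of $\cC^{\theta}$. For $\theta=2$ this follows from Theorem \ref{th known}(ii). For $\theta<2$ it follows from Theorem \ref{th known}(iii) and the Sobolev extension and embedding theorems. Hence $v$ satisfies \eqref{collatz} up to an error of at most $Nh^{\theta}$. With $E=\max_{Q_{h}}|\bar v_{h}-v|$ we get
$$
|\bar v_{h}-v|\leq Nh^{\theta}+E/2\quad\text{in }Q_{h}\setminus Q^{o}_{h}.
$$
Theorem \ref{th core} with $O=Q^{o}_{h}$ now gives $E\leq N\omega_{\theta}(h)+E/2$, which is the required estimate.
\end{proof}

\end{document}
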